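\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\title[Almost parallel classes and intersecting transversals]{\bf Triple systems with no almost parallel class, and latin squares whose transversals all meet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for large $v\equiv1\bmod 6$, a Steiner triple system of order $v$ with no almost parallel class exists if and only if $v=2^k-1$ or $v=2\cdot3^k+1$ for some $k$. This refutes a conjecture of Rosa and Colbourn. The main step shows that every such system is governed by sums in an abelian group, as in the $\Delta$-Lemma for latin squares. We also prove the conjecture of Ghafari and Wanless that every large even order admits a latin square whose transversals meet in pairs, although no entry lies in all of them.
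\end{abstract}

\maketitle

\section{Introduction}

We view a \emph{latin square} of order $n$ as a set of $n^2$ triples (row, column, symbol), called \emph{entries}, in which any two coordinates determine the third. A \emph{transversal} consists of $n$ entries, no two of which agree in any coordinate. If a square has transversals, then an entry that belongs to all of them is \emph{pinned}.

A \emph{Steiner triple system} of order $v$ is a set $V$ of $v$ \emph{points} with a family of $3$-subsets, called \emph{blocks}, such that any two points lie in exactly one block. Such systems exist precisely when $v\equiv1,3\bmod6$. An \emph{almost parallel class} is a set of disjoint blocks covering all points but one. Put $x\circ x=x$, and for $x\ne y$ let $x\circ y$ be the third point of the block containing $x$ and $y$. The table of $\circ$ is a latin square. An almost parallel class exists exactly when this square has a transversal that is invariant under cyclic shifts of the three coordinates and meets the main diagonal once.

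The standard way to restrict transversals or almost parallel classes is to add up labels in an abelian group. One would like to know whether this is the only obstruction, and for which orders it can occur. We answer both questions for almost parallel classes in large systems. We also use sums of labels to settle a conjecture on latin squares.

\begin{theorem}\label{t:orders}
Let $v\equiv1\bmod6$ be sufficiently large. There is a Steiner triple system of order $v$ with no almost parallel class if and only if $v=2^k-1$ or $v=2\cdot3^k+1$ for some integer $k$.
\end{theorem}

\begin{theorem}\label{t:structure}
Let $\eps>0$ and let $v\equiv1\bmod6$ be sufficiently large. Suppose that a Steiner triple system of order $v$ has no almost parallel class. Then, after deleting at most $v^\eps$ points, we can label the other points by elements of an abelian group so that at least $v^{1-\eps}$ different labels occur and all surviving blocks have the same sum.
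\end{theorem}

\begin{theorem}\label{t:meet}
For all sufficiently large even $n$, there is a latin square of order $n$ that has a transversal, has no two disjoint transversals, and has no pinned entry.
\end{theorem}

Theorem~\ref{t:meet} is proved in Section~\ref{s:meet}. Theorems~\ref{t:orders} and~\ref{t:structure} occupy Sections~\ref{s:three}--\ref{s:orders}.

Egan and Wanless \cite{EW} found latin squares with a pinned entry for every even order $n\ge10$, and Ghafari and Wanless \cite{GW} raised the number of pinned entries to $\lfloor n/6\rfloor$. Theorem~\ref{t:meet} is the conjecture with which \cite{GW} ends. It is studied further, but left open, in \cite{GW2}.

Wilson (see \cite{RC}) observed that the projective system of order $2^k-1$, for odd $k\ge3$, has no almost parallel class. Its points are the nonzero vectors of $\Z_2^k$. Each block sums to zero, as does the whole point set, so the uncovered point would have to be zero. Bryant and Horsley \cite{BH} constructed a second family, of orders $2\cdot3^k+1$. These two families give the ``if'' part of Theorem~\ref{t:orders}. Rosa and Colbourn \cite{RC} conjectured that examples exist for every order $v\equiv1\bmod6$ greater than $13$. By Theorem~\ref{t:orders}, only finitely many orders remain to be found.

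In the other direction, Brouwer \cite{Bro} conjectured that every Steiner triple system has at least $(v-4)/3$ disjoint blocks. Alon, Kim and Spencer \cite{AKS} covered all but $O(v^{1/2}\log^{3/2}v)$ points, and Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} covered all but $O(\log v/\log\log v)$. Montgomery \cite{Mon} then proved Brouwer's conjecture for large $v$. When $v\equiv1\bmod6$ his theorem leaves four points uncovered. Theorem~\ref{t:orders} says exactly when one more block can be guaranteed.

We use the theorem of \cite{KPSY} as a black box. From \cite{Mon} we take the idea of switching along two $4$-cycles that share three colours, and the idea of a structure that adds up uncovered points.

\section{Transversals that meet in pairs}\label{s:meet}

In this section $n$ is even and latin squares are indexed by $\Z_n$. For an entry $(r,c,s)$ let $\Delta(r,c,s)=s-r-c$. The $\Delta$-Lemma \cite{Eva,WW} states that the values of $\Delta$ on a transversal add up to $n/2$. To complete transversals we use the following special case of the main theorem of M\"uyesser and Pokrovskiy \cite{MP}.

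\begin{theorem}\label{t:MP}
Fix $C$ and let $n$ be large. Suppose that $X,Y,Z\subseteq\Z_n$ satisfy $|X|=|Y|=|Z|\ge n-C$ and $\sum X+\sum Y=\sum Z$. Then there is a bijection $\phi:X\to Y$ with $\{x+\phi(x):x\in X\}=Z$.
\end{theorem}

Our building block is a pattern on three rows that recurs in the squares of \cite{GW}. For $a\in\{0,1,2\}$ and $b\in\Z_n$, let
\[
D(a,b)=\begin{cases}
2&\text{if $a=0$, $b$ is even and $b\ne0$},\\
1&\text{if $(a,b)\in\{(0,0),(0,1),(1,0)\}$},\\
-1&\text{if $(a,b)=(1,1)$},\\
-2&\text{if $a=2$ and $b$ is even},\\
0&\text{otherwise.}
\end{cases}
\]
Let $w$ be a unit of $\Z_n$ and let $\rho,\gamma\in\Z_n$. A \emph{$w$-switch} on the addition table of $\Z_n$ adds $wD(a,b)$ to the symbol in cell $(\rho+wa,\gamma+wb)$, for all $a$ and $b$. This permutes the symbols within each row and each column. The entries with $(a,b)=(1,0)$ and $(a,b)=(1,1)$ are the \emph{high} and \emph{low} entries of the switch.

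The three rows of a $w$-switch contribute $iw$ to the sum of $\Delta$ over a transversal, where $-3\le i\le3$. The value $i=3$ requires the high entry and $i=-3$ requires the low entry.

\begin{proof}[Proof of Theorem~\ref{t:meet}]
Let $u$ be the least prime above $25$ that does not divide $n$, so $u=O(\log n)$. Choose $j\in\{3,4\}$ so that
\[
d=n/2-(3j-1)-8u
\]
is even. Apply $j$ different $1$-switches with low entries in columns $1,\dots,j$, and three $u$-switches with low entries in columns $1,2,3$. Also exchange the symbols of two rows $\rho$ and $\rho+d$ in every even column. Choose the rows so that no row is altered twice and the high entries have distinct symbols. The result is a latin square, and its high entries lie in distinct columns.

For any transversal, the $\Delta$-Lemma gives
\[
\alpha+\beta u+\iota d\equiv n/2\bmod n,
\]
where $|\alpha|\le12$ comes from the $1$-switches, $|\beta|\le9$ comes from the $u$-switches and $\iota\in\{-1,0,1\}$. Since $25<u=O(\log n)$, we must have $\iota\ne0$ and $(\alpha,\beta)=\iota(3j-1,8)$. If $\iota=-1$, then the transversal misses at most one low entry from each of the two families of switches. It then has two entries in one of the columns $1,2,3$, which is impossible. Hence $\iota=1$, and the transversal contains at least two of the three high entries of the $u$-switches. Therefore any two transversals meet.

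It remains to find a transversal that avoids a given entry $e$. Omit one switch from each family, including the switch whose high entry is $e$ if there is one. Take the high entries of all other switches. In the first row of each $w$-switch take an entry with $\Delta=2w$, and in the first of the two exchanged rows take one with $\Delta=d$. In each remaining altered row, and in the row of $e$ if that is unaltered, take an entry with $\Delta=0$. Each of these choices has at least $n/2-1$ candidates, so we can avoid $e$ and avoid repeating a column or symbol. The values of $\Delta$ add up to $n/2$, so Theorem~\ref{t:MP} completes our selection to a transversal.
\end{proof}

\section{Covering all but three points}\label{s:three}

From now on, $V$ is the point set of a Steiner triple system of large order $v$. We write $\pi_a$ for the involution $x\mapsto a\circ x$, and $A\circ B$ for $\{a\circ b:a\in A,\,b\in B\}$. A set of points is \emph{tiled} if it is a union of disjoint blocks. Random points are uniform and independent unless stated otherwise.

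Our starting point is the following case of \cite[Corollary~4.6]{KPSY}.

\begin{theorem}\label{t:KPSY}
Fix $\eps>0$ and let $n$ be large. Let $V_1,V_2,V_3$ be disjoint $n$-sets. Consider a family of triples, each with one point in every $V_i$, no two of which share two points. Call two points adjacent if they lie in a common triple. Suppose that, for all $i\ne j$, each point of $V_i$ has $(1\pm n^{-\eps})n/3$ neighbours in $V_j$, and any two points of $V_i$ have $(1\pm n^{-\eps})n/9$ common neighbours in $V_j$. Then there are at least $n-\log n$ disjoint triples.
\end{theorem}

A \emph{centre} is an ordered pair $(r,c)$ of distinct points. Given points $c_1,r_1,r'$, put
\begin{equation}\label{e:leaf}
\begin{aligned}
s_1&=r\circ c_1,& s_2&=c_1\circ r_1,& s_3&=r_1\circ c,\\
c_1'&=s_1\circ r',& r_1'&=s_2\circ c_1',& c'&=s_3\circ r_1'.
\end{aligned}
\end{equation}
The nine points other than $r$ and $c$ form a \emph{leaf}, with \emph{first end} $r'$ and \emph{second end} $c'$. The leaf is \emph{proper} if all eleven points are distinct. A proper leaf is tiled by
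\[
\{c_1,r_1,s_2\},\quad\{r',c_1',s_1\},\quad\{r_1',c',s_3\}.
\]
If its ends are replaced by the centre, then it is tiled by
\[
\{c_1',r_1',s_2\},\quad\{r,c_1,s_1\},\quad\{r_1,c,s_3\}.
\]
A \emph{star} consists of a centre and some disjoint proper leaves for that centre. Removing the two ends of any one leaf from a star leaves a tiled set.

A \emph{random leaf} is obtained by choosing $c_1,r_1,r'$ at random. Each of its nine points is uniformly distributed. Suppose that $r$ and $c$ are random as well, and let
\begin{equation}\label{e:ss}
s=r\circ c,\qquad s'=r'\circ c'.
\end{equation}
Then $s_1,s_2,s_3,r,r'$ are uniform and independent. It follows from the latin property that any two of the thirteen points in \eqref{e:leaf} and \eqref{e:ss} are independent, except for the pair $s,s'$.

We join stars together according to the following graph $\cW$. Take an $11$-cycle with its vertices marked $1,2,3,4,0,1,2,3,4,0,0$ in order. For $0\le i\le4$, add a vertex $h_i$ adjacent to the vertices marked $i$. There are $16$ vertices and $22$ edges. Any two marks alternate around the cycle. Hence $\cW$ is $2$-edge-connected, and its only cuts of size two are the pairs of edges at $h_1,\dots,h_4$.

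Give each edge of $\cW$ an orientation, a centre and an independent random leaf, and place the ends of the leaf at the ends of the edge. Given \emph{inputs} $w=(w_1,\dots,w_4)\in V^4$, place $w_i$ at $h_i$. Each vertex now holds three points, and is \emph{satisfied} if they have the form $a,b,a\circ b$.

\begin{lemma}\label{l:wiring}
Choose a root vertex of $\cW$, and let $E$ be the event that all other vertices are satisfied. Let $S$ be a set of edges whose removal leaves $k$ components. Then the probability of $E$, given the leaves on $S$, is at most $v^{k-16}$. It equals $v^{-15}$ if $k=1$. If $S$ is the pair of edges at a satisfied non-root vertex $h_i$, then it equals $v^{-14}$.
\end{lemma}

\begin{proof}
Take a rooted spanning tree in each component, using the given root in its own component. Expose the leaves on the edges outside these trees. Then expose the others, working towards the roots. When we reach the edge from a vertex to its parent, the other two points at that vertex are known. So the vertex is satisfied with conditional probability exactly $1/v$. There are $16-k$ such steps.
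\end{proof}

Thus, conditional on $E$, each leaf has its original distribution, and two leaves are independent unless their edges meet at one of $h_1,\dots,h_4$. When the root is $h_0$, let $\theta_w$ be the conditional distribution of the ordered triple of points at $h_0$.

\begin{lemma}\label{l:adder}
Fix $0<\eps\le1/1000$. Let $K\subseteq Y\subseteq V$, with $|K|\le v^{1/10}$ and $|Y|\le v^{1-\eps}$, and let $\cA\subseteq V^3$. We can choose centres for the edges of $\cW$ and a set $A\subseteq V\setminus Y$ with the following properties.
\begin{enumerate}[\rm(a)]
\item $|A|\le v^{0.995}$, and $A$ is the disjoint union of the $22$ centres and a tiled set.
\item Suppose that $w_1,\dots,w_4$ are distinct, that each lies in $K$ or outside $Y\cup A$, and that $\theta_w(\cA)\ge v^{-\eps/2}$. Then there are distinct $a,b,c\in A$ with $(a,b,c)\in\cA$ such that $(A\cup\{w_1,\dots,w_4\})\setminus\{a,b,c\}$ is tiled.
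\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le i\le4$, let $\beta_i(x)$ be the probability that the two leaves at $h_i$ share a point, given that their ends at $h_i$ have product $x$. Call $x$ \emph{awkward} if some $\beta_i(x)>v^{-1/2}$. The average of $\beta_i$ over $V$ is at most $81/v$, so there are $O(v^{1/2})$ awkward points. If the centres are random, then pairwise independence shows that $\beta_i(x)$ has expectation at most $81/v$ for each fixed $x$. We can therefore choose disjoint centres outside $Y$ so that no point of $K$ is awkward, and each random leaf is proper with probability at least $1-v^{-1/2}$. Begin $A$ with the centres. Add disjoint blocks outside $Y$ until every awkward point lies in $Y\cup A$.

We now add leaves in rounds. In each round, sample $N=\lceil v^{0.99}\rceil$ random leaves for every edge. Keep those that are proper, avoid the current set $Y\cup A$, and meet no other leaf sampled in that round.

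Fix inputs $w$, none awkward, with $\theta_w(\cA)\ge v^{-\eps/2}$. A choice of one leaf for each edge is a \emph{solution} if the leaves are proper, disjoint and outside $Y\cup A$, every vertex except possibly $h_0$ is satisfied, and the triple at $h_0$ lies in $\cA$. By Lemma~\ref{l:wiring}, a random choice is a solution with probability
\[
p\ge v^{-15}\big(v^{-\eps/2}-O(v^{-\eps})\big)\ge\tfrac12v^{-15-\eps/2}.
\]
The number of solutions among the sampled leaves has mean $pN^{22}$. Removing a nonempty set $S$ of edges from $\cW$ leaves at most $|S|$ components. So two choices that agree exactly on $S$ are both solutions with probability at most $pv^{|S|-16}$. The variance divided by the square of the mean is therefore at most
\[
\sum_{S\ne\emptyset}p^{-1}N^{-|S|}v^{|S|-16}=O\big(v^{\eps/2-1}(v/N)^{22}\big)=o(1).
\]
A given solution meets another sampled leaf with probability $O(N/v)=o(1)$. Hence, with probability $1-o(1)$, all the leaves of some solution are kept.

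We may thus choose each round to provide solutions for at least half of the inputs that still lack one. After $O(\log v)$ rounds none is left, and (a) holds. For (b), remove the ends of the leaves of a solution from their stars. What remains of $A$ is tiled. The $44$ ends and the four inputs form $15$ blocks and the triple at $h_0$.
\end{proof}

We call $A$ an \emph{adder}. Note that $|A|\equiv2\bmod3$.

\begin{lemma}\label{l:three}
Fix $0<\eps\le1/1000$. Suppose that $|Y|\le v^{1-\eps}$ and $|V\setminus Y|\equiv0\bmod3$. Let $\Omega\subseteq V^2$ have size at most $v^2/12$. Then $V\setminus Y$ is the disjoint union of a tiled set and three points, no two of which form a pair in $\Omega$.
\end{lemma}

\begin{proof}
Let $\cA$ be the set of triples in which no two coordinates, in either order, form a pair in $\Omega$. Any two coordinates are uniform and independent under $\theta_w$, so $\theta_w(\cA)\ge1/2$ for all $w$. Put $k=\lceil\log v\rceil$. Use Lemma~\ref{l:adder}, with $\eps/2$ and $K=\emptyset$, to construct adders $A_1,\dots,A_{3k-3}$ in turn, each avoiding $Y$ and the earlier adders.

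Divide the remaining points at random into three equal parts, and consider the blocks with a point in each part. The degrees and codegrees in Theorem~\ref{t:KPSY} have means $v/9+O(v^{1-\eps})$ and $v/27+O(v^{1-\eps})$. They change by $O(1)$ when two points are exchanged. By Azuma's inequality the hypotheses of that theorem hold, with $\eps/2$, for some partition. So we can cover all but exactly $3k$ of the remaining points by disjoint blocks.

Use four of the uncovered points as inputs to $A_{3k-3}$. Use the three points that it leaves, and one more uncovered point, as inputs to $A_{3k-4}$. Continuing down to $A_1$ gives the result.
\end{proof}

\section{Systems with no almost parallel class}\label{s:structure}

In this section and the next, $v\equiv1\bmod6$ and our system has no almost parallel class. We first show that it has little flexibility, and then deduce that it comes from a group.

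A \emph{fan} is a set $\Gamma$ of points with a subset $K$ of \emph{options}, such that $\Gamma\setminus\{s\}$ is tiled for each $s\in K$. Given $\delta>0$, let $m=\lceil v^\delta\rceil$. A fan is \emph{wide} if it has at least $m$ options and at most $v^{\sqrt\delta}$ points.

\begin{lemma}\label{l:nofan}
Fix $0<\delta<1/100$ and let $v$ be large. There are disjoint sets $F_1,\dots,F_{14}$, each of size at most $v^{1-\delta/40}$, and a set $Z_0$ of size at most $14v^{\sqrt\delta}$, such that every wide fan meets each of the sets $F_i\cup Z_0$.
\end{lemma}

\begin{proof}
Let $m_0=\lceil v^{\delta/4}\rceil$. We first find $56$ disjoint stars, each with the following property:
\begin{equation}\label{e:hit}
\text{if $|A|,|B|\ge m_0$, then $A\circ B$ contains the first end of one of its leaves.}
\end{equation}
The argument is the usual union bound for random Cayley graphs (compare \cite{AO}). Let $k=\lceil v^{\delta/20}\rceil$. As $m_0>k^3$, we can greedily find $k$-subsets $A'\subseteq A$ and $B'\subseteq B$ for which $D=A'\circ B'$ has size $k^2$. There are at most $v^{2k}$ such sets $D$, and it suffices to hit all of them.

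Choose $56$ disjoint centres for which a random leaf is improper with probability at most $(\log v)/v$. Sample $N=\lceil v^{1-\delta/30}\rceil$ leaves for each centre, one at a time. Keep those that are proper and avoid all centres and all earlier samples.

Fix $D$ and one of the centres. Let the \emph{weight} of a point be the probability that it lies in a random leaf for this centre, given that the first end lies in $D$. Each weight is at most $9/k^2$, and their total is at most $9$. The sampled leaves have independent weights, each at most $81/k^2$, with expected sum $O(N/v)$. By Chernoff's bound this sum is below $1/4$ except with probability $e^{-\Omega(k^2)}$. While it is below $1/4$, the next leaf for our centre is kept and has its first end in $D$ with probability at least $k^2/(2v)$. So the star misses $D$ with probability at most
\[
e^{-\Omega(k^2)}+e^{-Nk^2/(2v)}=o(v^{-2k}).
\]
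This proves \eqref{e:hit}.

Divide the stars into $14$ groups of four, and let $F_i$ be the union of the $i$th group. It is enough to show that no two disjoint wide fans avoid $F_i$. We can then form $Z_0$ by taking, for each $i$, one wide fan that avoids $F_i$ if there is one.

Suppose that $\Gamma_1,\Gamma_2$ are two such fans, with sets $K_1,K_2$ of $m$ options each. Let $S_1,\dots,S_4$ be the stars in $F_i$. Write $S_j(x,A)$ for the set of second ends of those leaves of $S_j$ whose first end is in $x\circ A$. Splitting $A$ into sets of size $m_0$ and using \eqref{e:hit}, we see that $|S_j(x,A)|\ge\lfloor|A|/m_0\rfloor$ for all but at most $|A|$ points $x$.

The set $Y=F_i\cup\Gamma_1\cup\Gamma_2$ has size $1\bmod3$. By Lemma~\ref{l:three}, with $O(mv)$ forbidden pairs, we can tile all of $V\setminus Y$ except three points $x,y,z$ for which both
\[
A=S_2\big(z,S_1(x,K_1)\big)\quad\text{and}\quad B=S_3(y,K_2)
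\]
have size at least $m_0$. Apply \eqref{e:hit} to $S_4$. We obtain options $k_1\in K_1$ and $k_2\in K_2$, and a leaf of each $S_j$ with ends $a_j,b_j$, such that
\[
\{x,k_1,a_1\},\quad\{z,b_1,a_2\},\quad\{y,k_2,a_3\},\quad\{b_2,b_3,a_4\}
\]
are blocks. Hence $V\setminus\{b_4\}$ is tiled, a contradiction.
\end{proof}

For the rest of the proof we consider an arbitrary sequence of systems with no almost parallel class, with $v\to\infty$. We apply Lemma~\ref{l:nofan} with $\delta\to0$ sufficiently slowly, and in particular with $\delta\ge1/\log\log v$. A number or set is \emph{small} if its size is at most $v^{o(1)}$. Thus $m$ and $Z_0$ are small, and $|F_i\cup Z_0|\le v/\log^3v$. \emph{Almost all} means a proportion $1-o(1)$. Error terms are uniform in the points under discussion. When we single out the points that have some property for almost all choices of another variable, we do so using one fixed error function, chosen by Markov's inequality.

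A \emph{link} is a triple $(x,X,x')$, where the \emph{ends} $x,x'$ are distinct points outside the \emph{interior} $X$, and both $X\cup\{x\}$ and $X\cup\{x'\}$ are tiled. We also allow \emph{trivial} links $(x,\emptyset,x)$. There are two ways to make new links.
\begin{itemize}
\item \emph{Concatenate} $(x,X,x')$ and $(x',X',x'')$, which share only $x'$, to get $(x,X\cup X'\cup\{x'\},x'')$.
\item \emph{Reflect} $(x,X,x')$ in $y$ to get $(y\circ x,X\cup\{x,x',y\},y\circ x')$. Here $y$, $y\circ x$ and $y\circ x'$ must lie outside the original link.
\end{itemize}
Concatenating with a trivial link has no effect, and a trivial link reflects to a trivial link. Links that share one end and are otherwise disjoint form a fan, whose options are their ends. If the thirteen points in \eqref{e:leaf} and \eqref{e:ss} are distinct, then they form a link with ends $s$ and $s'$. We call it an \emph{elementary} link.

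A random link $(x,X,x')$ is \emph{$\ell$-spread} if the following hold. Its distribution is unchanged by exchanging the ends, each end is uniform, $|X|\le\ell$, and $\PP(w\in X\mid x)\le\ell/v$ for all $w$ and $x$. Also, it avoids $F_1\cup Z_0$ whenever it is nontrivial. Its \emph{kernel} is the symmetric doubly stochastic matrix $\mu$ whose row $\mu_x$ is the distribution of $x'$ given $x$. We write $\|\cdot\|$ for total variation distance.

Given an equivalence relation $\sim$ on $V$ and permutations $g,h$ of $V$, write $g\approx h$ if $g(x)\sim h(x)$ for almost all $x$.

\begin{lemma}\label{l:equiv}
There are a small $\ell$, an $\ell$-spread random link with kernel $\mu$, and an equivalence relation $\sim$ on $V$, with the following properties.
\begin{enumerate}[\rm(a)]
\item Each $\mu_x$ gives mass at least $1-v^{-1/10}$ to some set of $m$ points.
\item If $x\sim y$ then $\|\mu_x-\mu_y\|=o(1)$. Each class of $\sim$ has at most $2m$ points.
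\item For almost all $a$, there is a set of $(1-o(1))v$ points on which $x\sim y$ implies $a\circ x\sim a\circ y$.
\item For almost all $(a,b,c)$, we have $\pi_a\pi_b\pi_c\approx\pi_c\pi_b\pi_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (a) holds for every $\ell$-spread link with $\ell\le36v^{\sqrt\delta/2}$. Suppose that it fails at $x$. We choose links from $x$ one at a time, each with $\mu_x(X)\le v^{-1/2}$. While there are fewer than $m$ ends, a random link from $x$ has a new end with probability at least $v^{-1/10}$. That end lies in an earlier interior with probability at most $mv^{-1/2}$. The interior meets an earlier link with probability at most $m\ell(\ell+1)/v$, and has $\mu_x(X)>v^{-1/2}$ with probability at most $\ell v^{-1/2}$. So the process continues until it gives a wide fan avoiding $F_1\cup Z_0$, contrary to Lemma~\ref{l:nofan}.

Let $\Ent(\mu)$ be the average entropy of the rows of a kernel. By (a), $0\le\Ent(\mu)\le\log m+1$ for all the links just considered.

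Choose the thirteen points of \eqref{e:leaf} and \eqref{e:ss} at random. If they do not form a link avoiding $F_1\cup Z_0$, replace them by the trivial link at $s$. This gives an $11$-spread link, whose kernel we call $\lambda$. The replacement changes the pair of ends with probability $o(1)$.

Starting from $\lambda$, we repeat the following step. Given an $\ell$-spread link with kernel $\mu$, put $\nu=(I+\lambda+\mu)/3$. Concatenate a link drawn according to $\nu$ with one drawn according to $\mu$, independently given their common end. If the two outer ends coincide, use the trivial link. Reflect the result in random points, once or twice with equal probability, and exchange the ends with probability $1/2$. If these operations fail to give a trivial link or a link avoiding $F_1\cup Z_0$, use the trivial link at the first end instead.

The probability of failure is $O((\ell^2+|F_1\cup Z_0|)/v)=O(\log^{-3}v)$. The new distribution is symmetric and its first end is uniform. That end is independent of everything chosen before the last reflection. It is also independent of the point used for that reflection, taken on its own. Hence the new link is $(2\ell+7)$-spread.

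Before failures are replaced, the new kernel is the average $\rho$ of $\phi\omega\phi^{-1}$. Here $\omega=(\nu\mu+\mu\nu)/2$, and $\phi$ is a random permutation $\pi_y$ or $\pi_{y'}\pi_y$. Concavity gives
\begin{equation}\label{e:ent}
\Ent(\mu)\le\Ent(\nu\mu)\le\Ent(\omega)\le\Ent(\rho).
\end{equation}
Replacing failures changes the entropy by $O(\log^{-2}v)$. We perform $\lceil\frac12\sqrt\delta\log_2v\rceil$ steps, during which $\ell\le36v^{\sqrt\delta/2}$. At one of them, $\Ent(\rho)-\Ent(\mu)=O(\sqrt\delta)=o(1)$. Fix this $\mu$.

By Pinsker's inequality, if a mixture has entropy within $o(1)$ of the average entropy of its constituents, then their average distance from it is $o(1)$. Apply this to the first inequality in \eqref{e:ent}. It shows that $\|\mu_{x'}-(\nu\mu)_x\|$ has average $o(1)$ when $(x,x')$ is drawn according to $I$, $\lambda$ or $\mu$. Consequently
\begin{equation}\label{e:close}
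\|\mu_x-\mu_{x'}\|\text{ has average $o(1)$ when $(x,x')$ is drawn according to $\lambda$ or $\mu$.}
\end{equation}
Also $\nu\mu$, and hence $\omega$, is within $o(1)$ of $\mu$ in average distance between rows. The last inequality in \eqref{e:ent} now shows that both $\pi_y\mu\pi_y$ and $\pi_y\rho\pi_y$ are within $o(1)$ of $\rho$, for almost all $y$. Therefore $\mu$ is within $o(1)$ of $\rho$, and
\begin{equation}\label{e:inv}
\|\pi_a(\mu_x)-\mu_{a\circ x}\|=o(1)\text{ for almost all $(a,x)$.}
\end{equation}

Call $x$ \emph{stable} if $\mu_x$ gives mass $1-o(1)$ to points $x'$ with $\|\mu_x-\mu_{x'}\|=o(1)$. By \eqref{e:close}, almost all points are stable. If $x,y$ are stable and $\|\mu_x-\mu_y\|\le1/2$, then some $\mu_{x'}$ is close to both, so $\|\mu_x-\mu_y\|=o(1)$. Declare $x\sim y$ in this case, and also when $x=y$. This is an equivalence relation. By (a), the rows indexed by one class give mass $1-o(1)$ to a common set of $m$ points. Since $\mu$ is doubly stochastic, (b) follows. Property (c) follows from \eqref{e:inv}.

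For (d), consider the random points of \eqref{e:leaf} and \eqref{e:ss}, and put $P=\pi_{s_3}\pi_{s_2}\pi_{s_1}$. By \eqref{e:close}, $s\sim s'$ with probability $1-o(1)$. Both $(r',s)$ and $(r',s')$ are uniform pairs, so (c) gives $P(r')=r'\circ s'\sim r'\circ s$ with probability $1-o(1)$. Thus $P\approx\pi_s$ for almost all $(s_1,s_2,s_3,r)$. The relation $\approx$ is preserved by right multiplication by any permutation, and by left multiplication by any $\pi_a$ as in (c). Hence $P^{-1}\approx\pi_s^{-1}=\pi_s\approx P$.
\end{proof}

Next we extract a group. Passing from almost associativity to a group is a familiar step; see Gowers and Long \cite{GL} and the work of Levi discussed there. We need a version that works modulo $\sim$.

\begin{lemma}\label{l:group}
There are a finite abelian group $G_0$ with $|G_0|\ge v/(5m)$, an element $\kappa\in G_0$, a map $f_0:V\to G_0$, and a set of $(1-o(1))v$ points called \emph{sound}, with the following properties.
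\begin{enumerate}[\rm(a)]
\item The distribution of $f_0$ at a random point is within $o(1)$ of uniform.
\item If $p$ is sound, then $f_0(p)+f_0(y)+f_0(p\circ y)=\kappa$ for almost all $y$.
\item Any two sound points with the same value of $f_0$ are joined by a small link whose interior avoids any prescribed small set.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a point $e$ as in Lemma~\ref{l:equiv}(c) such that $\pi_a\pi_e\pi_y\approx\pi_y\pi_e\pi_a$ for almost all $(a,y)$. Let $U$ be the set of points $a$ that are as in Lemma~\ref{l:equiv}(c) and satisfy this relation for almost all $y$. Almost all points lie in $U$. Put $\tau_a=\pi_e\pi_a$, and note that $\tau_x(y)=\tau_y(x)$. A \emph{word} is a product of at most ten permutations $\tau_a^{\pm1}$ with $a\in U$.

Multiplication by a word on either side preserves $\approx$. For $a\in U$ we have $\tau_a\tau_y\approx\tau_y\tau_a$ for almost all $y$. So every word $g$ satisfies
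\begin{equation}\label{e:word}
g(\tau_y(x))\sim\tau_y(g(x))\text{ for almost all $(x,y)$.}
\end{equation}
This has two consequences. First, suppose that words $g,h$ satisfy $g(x)\sim h(x)$ for at least half of all $x$. For almost all such $x$ and almost all $y$, we get $g(\tau_y(x))\sim h(\tau_y(x))$. Since $y\mapsto\tau_y(x)$ is a bijection, $g\approx h$. Thus $\approx$ is a genuine equivalence relation on words, defined by agreement modulo $\sim$ at half of the points. Second, \eqref{e:word} can be rewritten as
\begin{equation}\label{e:act}
g\tau_x\approx\tau_{g(x)}\text{ for almost all $x$.}
\end{equation}
So every word is equivalent to one of the form $\tau_{g(x)}\tau_x^{-1}$, and the classes of words form a group $G_0$. We may choose $x$ so that both factors commute, up to $\approx$, with another given word. Hence $G_0$ is abelian, and we write it additively.

Let $f_0(a)$ be the class of $\tau_a$ for $a\in U$, and let $f_0(a)=0$ otherwise. By \eqref{e:act}, the distribution of $f_0$ is within $o(1)$ of each of its translates. Averaging gives (a). Taking $g=\tau_a$ in \eqref{e:act} shows that $f_0(a)+f_0(b)=f_0(e\circ c)$ for almost all $(a,b)$, where $c=a\circ b$. So $f_0(a)+f_0(b)+f_0(c)$ almost always agrees with a function of $c$. By symmetry it almost always agrees with a function of $a$. As $a$ and $c$ are independent, it almost always equals a constant $\kappa$. The sound points are the points of $U$ that satisfy (b).

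If $a,b\in U$ and $f_0(a)=f_0(b)$, then
\begin{equation}\label{e:fibre}
a\circ x\sim b\circ x\text{ for almost all $x$.}
\end{equation}
By Lemma~\ref{l:equiv}(b), $f_0$ takes each value at most $4m$ times on $U$. This gives the bound on $|G_0|$.

For (c), let $p\ne p'$ be the two points. Apply $\pi_y$ to get $p_1,p_1'$, and then $\pi_{y'}$ to get $p_2,p_2'$, where $y,y'$ are random. With probability $1-o(1)$, the six new points are distinct and avoid $p$, $p'$ and the prescribed set, and $p_2\sim p_2'$ by (b) and \eqref{e:fibre}. Let $Y$ consist of the prescribed set and $p,p',y,p_1,p_1',y'$. The point $p_2$ is uniform and is independent of each single point of $Y$, so $\mu_{p_2}(Y)$ has expectation $o(1)$. By Lemma~\ref{l:equiv}(a) and (b), we can choose $y,y'$ so that some $w\notin Y$ has mass at least $v^{-1/4}$ under both $\mu_{p_2}$ and $\mu_{p_2'}$.

The interior of our random link meets a given small set with probability at most $v^{-1+o(1)}$, conditional on one end. So there are links from $p_2$ and $p_2'$ to $w$ with disjoint interiors that avoid $Y\cup\{p_2,p_2'\}$. Concatenate them, and reflect in $y'$ and then in $y$.
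\end{proof}

We now remove the errors. The next lemma implies Theorem~\ref{t:structure}, since our sequence of systems was arbitrary.

\begin{lemma}\label{l:exact}
There are a small set $Z$, a finite abelian group $G$, an element $\kappa\in G$, a labelling $f:V\setminus Z\to G$ and a small integer $q\ge1$, with the following properties. Write $V_a=f^{-1}(a)$.
\begin{enumerate}[\rm(a)]
\item The labels on every block that avoids $Z$ add up to $\kappa$.
\item $\sum_{a\in G}\big||V_a|-q\big|$ is small.
\item If $a\ne b$ and $|V_a|=|V_b|=q$, then $V_a$ and $V_b$ are the sets of options of two disjoint small fans that avoid $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nontrivial link $(x,X,x')$ is \emph{sound} if its ends are sound, and its \emph{value} is then $f_0(x')-f_0(x)$.

\medskip\noindent\textbf{Step 1: adding values.}
Let $(p_0,p_0')$ and $(u_0,u_0')$ be pairs formed from four distinct sound points. Choose $y_1,y_2,y$ at random. Apply $\pi_{y_1}$ to the first pair to get $(p,p')$, and $\pi_{y_2}$ to the second to get $(u,u')$. Then apply $\pi_y$ to $(p,p')$ and $\pi_{y'}$ to $(u,u')$, where $y'=(y\circ p')\circ u$. The resulting pairs have the form $(a,b)$ and $(b,c)$. We call this \emph{aligning} the pairs.

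Each of the eleven new points is uniform. Apart from $a=c$, any coincidence between two of them determines one of $y_1,y_2,y$ from the other two. So we can make them distinct, except that possibly $a=c$, and make them sound and outside any prescribed set of size $o(v)$. By Lemma~\ref{l:group}(b) we can also ensure that
\[
f_0(b)-f_0(a)=f_0(p_0')-f_0(p_0),\qquad f_0(c)-f_0(b)=f_0(u_0')-f_0(u_0).
\]
In particular, two disjoint sound links with values $g$ and $g'\ne-g$ can be reflected and concatenated to give a sound link of value $g+g'$.

\medskip\noindent\textbf{Step 2: there are few values.}
We claim that there are no $4m$ disjoint sound links with distinct values, each of size $O(m)$, that avoid $F_i\cup Z_0$. Otherwise, choose a random point $x$ and reflect each link $(p,X,p')$ in $x\circ p$, so that one end becomes $x$. For each link, with probability $1-o(1)$, the three new points avoid $F_i\cup Z_0$ and all the original links, and $f_0$ takes the value $f_0(x)+f_0(p)-f_0(p')$ at the other end. Fix $x$ so that this happens for at least $3m$ links. The points $x\circ p$ are distinct, and so are the other ends. Hence each of these links meets at most two others outside $x$. Some $m$ of them form a wide fan, contrary to Lemma~\ref{l:nofan}.

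\medskip\noindent\textbf{Step 3: the set $Z$.}
Take a maximal family of disjoint sound elementary links that have distinct values and avoid $Z_0$. Each has $13$ points and so avoids some $F_i$. By Step~2 there are fewer than $56m$ of them. Let $Z$ consist of $Z_0$ and their points. Fewer than $56m$ values occur on sound elementary links that avoid $Z$.

Put $M=m^{31}$. If some value occurs on such a link but not on $M$ disjoint ones, add to $Z$ the points of a maximal disjoint family of such links with that value. Repeat this as long as possible. Each value is treated at most once, so $Z$ stays small. For each surviving value, \emph{reserve} $M$ disjoint sound elementary links of that value that avoid $Z$. All further new points will be chosen outside $Z$ and the reserved links.

Let $H\le G_0$ be generated by the surviving values. Let $H_i$ be generated by those for which at least $M/14$ of the reserved links avoid $F_i$. Then $H=H_1+\dots+H_{14}$. If $|H_i|>4m$, then $H_i$ has $4m$ nonzero elements that are sums of at most $4m$ of its generators. Take a shortest sum for each, choose disjoint reserved links for all the terms, and apply Step~1. This contradicts Step~2. Therefore $|H|\le(4m)^{14}$. Put $G=G_0/H$, and write $\kappa$ also for its image in $G$.

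\medskip\noindent\textbf{Step 4: the labelling.}
For any point $p$, let $t_p$ be the random variable $\kappa-f_0(y)-f_0(p\circ y)$, where $y$ is random. Let $\{c_1,r_1,s_2\}$ be any block that avoids $Z$. Choose $s_1,s_3,r'$ at random and recover the other points from \eqref{e:leaf} and \eqref{e:ss}. Each of the ten new points is uniform. With probability $1-o(1)$ they are sound, avoid $Z$ and the given block, and are distinct except that possibly $s=s'$. In that event $f_0(s)-f_0(s')\in H$.

Each of the triples $(r,c,s)$, $(r',c',s')$, $(r',c_1',s_1)$ and $(r_1',c',s_3)$ is a uniform entry of the table of $\circ$. So with probability $1-o(1)$ each has $f_0$-sum $\kappa$, in which case
\[
f_0(s)-f_0(s')=t_{c_1}+t_{r_1}+t_{s_2}-\kappa.
\]
Here the three variables are evaluated at $y=s_1$, $y=s_3$ and $y=c_1'$, so they are independent. Their sum lies in $\kappa+H$ with probability $1-o(1)$. It follows that each lies in a single coset of $H$ with probability $1-o(1)$, and that the three cosets add up to $\kappa$.

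Every $p\notin Z$ lies in a block that avoids $Z$. Let $f(p)$ be the coset in which $t_p$ almost always lies. This proves (a). At sound points outside $Z$, $f$ is the image of $f_0$. So $f$ takes more than $|G|/2$ values, by Lemma~\ref{l:group}(a).

For $x\notin Z$, applying $\pi_x$ shows that
\[
\sum_a\big||V_a|-|V_{\kappa-f(x)-a}|\big|\le2|Z|+2.
\]
Every $g\in G$ is a difference of two labels, so $\sum_a\big||V_a|-|V_{a+g}|\big|\le4|Z|+4$. Averaging over $g$ gives (b), with $q=|V_b|$ for some $b$. Moreover $1\le q\le2v/|G|\le10m|H|$.

\medskip\noindent\textbf{Step 5: the fans.}
Suppose that $x\ne x'$ and $f(x)=f(x')$. For almost all $y$, the points $p_0=y\circ x$ and $p_0'=y\circ x'$ are sound, and $g=f_0(p_0)-f_0(p_0')$ lies in $H$. If $g=0$, link them by Lemma~\ref{l:group}(c). Otherwise use Step~1 to build a sound link of value $g$ from at most $|H|$ reserved links. Align $(p_0,p_0')$ with its ends, obtaining pairs $(a,b)$ and $(b,c)$. We now have a link from $b$ to $c$, and $f_0(a)=f_0(c)$. By Lemma~\ref{l:group}(c) it extends to a link from $a$ to $b$, which reflects back to a link from $p_0$ to $p_0'$. In either case, reflecting in $y$ gives a small link from $x$ to $x'$.

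In each of the two sets in (c), join one point to all the others in this way. We need at most $2q|H|=o(M)$ reserved links, so these can be chosen disjoint from each other and from the two sets. All other points can be chosen to avoid those already used. This proves (c).
\end{proof}

\section{The exceptional orders}\label{s:orders}

We keep the notation of Lemma~\ref{l:exact}. A block $\{z,y,y'\}$ with $z\in Z$ and $y,y'\notin Z$ is \emph{clean}, and its \emph{type} is $\kappa-f(y)-f(y')$. The \emph{types of $z$} are the types of the clean blocks through $z$.

By averaging, almost all $a\in G$ have the following three properties: $|V_a|=q$, only $o(v)$ clean blocks have type $a$, and only $o(v)$ points $p$ satisfy $2f(p)=\kappa-a$. Choose two such elements, and let $W$ be the union of the two fans given by Lemma~\ref{l:exact}(c). The next lemma is a converse to the summation argument.

\begin{lemma}\label{l:converse}
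Let $u$ be a point. For each $z\in Z\setminus\{u\}$ choose a clean block through $z$, so that these blocks are disjoint and avoid $W\cup\{u\}$. Extend $f$ to $V$ by giving each such $z$ the type of its block, and giving $u$ any label if $u\in Z$. Put
\[
\sigma=\sum_{x\in V}f(x)-\frac{v-1}{3}\,\kappa.
\]
If $f(u)=\sigma$, then $V\setminus\{u\}$ is tiled.
\end{lemma}

\begin{proof}
Let $\Gamma$ be one of the two fans that does not contain $u$, and let $K=V_a$ be its set of options. Let $Y$ consist of $\Gamma$, $u$ and the chosen blocks. Take an adder $A$ for $Y$ and $K$, with $\eps=1/1000$ and $\cA=\{(b,c,b\circ c):b,c\in V\}$. By Lemma~\ref{l:three} we can tile all of $V\setminus(Y\cup A)$ except three points $w_1,w_2,w_3$. It suffices to find $w_4\in K$ with $\theta_w(\cA)\ge1/(2q)$. Lemma~\ref{l:adder}(b) then tiles $A\cup\{w_1,\dots,w_4\}$, and $\Gamma\setminus\{w_4\}$ is tiled as well.

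Let $c_A$ be the sum of the labels of the $44$ points in the centres of $A$. All the blocks used so far have sum $\kappa$. So do the blocks that tile $A$ without its centres, or $\Gamma$ without an option. Hence $f(u)=\sigma$ gives
\begin{equation}\label{e:sum}
f(w_1)+f(w_2)+f(w_3)+c_A+a=16\kappa.
\end{equation}

Put random leaves on the edges of $\cW$, and condition on every vertex other than $h_4$ being satisfied. Let $p,p'$ be the two ends at $h_4$. By Lemma~\ref{l:wiring}, $\theta_w(\cA)$ is exactly the conditional probability that $p\circ p'=w_4$. The same lemma shows that, with probability $1-o(1)$, every leaf is proper and avoids $Z$, and each of the $15$ satisfied vertices holds three distinct points. In that event the ends of each leaf have the same sum of labels as its centre. Adding over the $15$ blocks and using \eqref{e:sum}, we get $f(p)+f(p')=\kappa-a$.

It follows that $p\circ p'\in K$, unless $p=p'$ or $p$ lies in a clean block of type $a$. Since $p$ is uniform, our choice of $a$ makes these exceptions have probability $o(1)$. As $|K|=q$, the required $w_4$ exists.
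\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:orders}]
The examples were described in the introduction. If the converse failed for infinitely many orders, we could take our sequence of systems to have those orders. So it suffices to show that all large members of the sequence have order $2^k-1$ or $2\cdot3^k+1$. Since there is no almost parallel class, the equation $f(u)=\sigma$ in Lemma~\ref{l:converse} never holds. Let $T_0$ be the small set of $a\in G$ such that $|V_a|\ne q$ or $V_a$ meets $W$. There are three cases.

\medskip\noindent\textbf{Case 1: every point of $Z$ has fewer than $v^{1/10}$ types.}

Let $T$ consist of $T_0$ and all types, so $|T|\le v^{1/10+o(1)}$. For a point $x\notin Z$ and $a\in G$, write $a^*=\kappa-f(x)-a$. Almost all points $x$ have the following properties:
\begin{itemize}
\item $x\notin Z$, $f(x)\notin T$, and $a^*\notin T$ for all $a\in T$;
\item for each $z\in Z$, the block through $x$ and $z$ is clean, and at least $v^{1/2}$ clean blocks through $z$ have the same type.
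\end{itemize}
Take such an $x$, and give each $z\in Z$ the type of its block through $x$ as its label. Every block through $x$ now has sum $\kappa$, so
\begin{equation}\label{e:sigma}
\sigma=\frac{v-1}{6}\,\kappa-\frac{v-3}{2}\,f(x).
\end{equation}
If some point $u$ had label $\sigma$, then we could greedily choose blocks of the required types for Lemma~\ref{l:converse}. Hence no point has label $\sigma$.

Each label outside $T$ occurs exactly $q$ times. For $a\in T$, the map $\pi_x$ matches the points labelled $a$ with the points other than $x$ labelled $a^*$. So $a$ occurs $q$ times, unless $a^*=f(x)$, in which case it occurs $q-1$ times. We conclude that $q=1$, that $\sigma=\kappa-2f(x)$, and that $v=|G|-1$.

Comparing with \eqref{e:sigma}, we see that $(|G|/2-4)f(x)$ is the same for almost all $x$. These points carry more than half of the elements of $G$ as labels, so $|G|/2-4$ annihilates $G$. An odd prime that divided $|G|$ would therefore divide $4$. Thus $|G|$ is a power of $2$, and $v=2^k-1$.

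\medskip\noindent\textbf{Case 2: two points $z_1,z_2\in Z$ each have at least $v^{1/100}$ types.}

Fix disjoint clean blocks, avoiding $W$, through the other points of $Z$. For $i=1,2$, take at least $v^{1/100}/2$ clean blocks through $z_i$ that have distinct types and avoid $W$ and the fixed blocks. Choose one of them, $B_i$, at random, and let $t_i$ be its type. Then $\sigma=C+t_1+t_2$ for a constant $C$.

Given $B_1$, there is probability $o(1)$ that $B_2$ meets $B_1$, that $\sigma\in T_0$, or that $V_\sigma$ meets $B_1$ or a fixed block. Given $B_2$, there is probability $o(1)$ that $V_\sigma$ meets $B_2$. So for some choice, Lemma~\ref{l:converse} applies with $u\in V_\sigma$. Hence this case cannot occur.

\medskip\noindent\textbf{Case 3: one point $z\in Z$ has at least $v^{1/10}$ types, and all others have fewer than $v^{1/100}$.}

Fix disjoint clean blocks, avoiding $W$, through the points of $Z\setminus\{z\}$. If we add a block of type $t$ through $z$, then $\sigma=C+t$ for a constant $C$. Let $T$ consist of $T_0$, the labels that occur on the fixed blocks, and all types of points of $Z\setminus\{z\}$. Then $|T|\le v^{1/50}$. For distinct $p,p'\notin Z$, we have:
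\begin{equation}\label{e:third}
\text{if $a=\kappa-f(p)-f(p')\notin T$, then $p\circ p'\in V_a\cup\{z\}$.}
\end{equation}

Call a clean block $\{z,y,y'\}$ of type $t$ \emph{typical} if none of $f(y)$, $f(y')$, $t$, $C+t$ lies in $T$. There are at least $v^{1/10}/2$ typical blocks. For each of them, Lemma~\ref{l:converse} forces $V_{C+t}\subseteq\{y,y'\}$. So either $q=1$, or $q=2$ and $f(y)=f(y')$. In both cases $V_{f(y')}\subseteq\{y,y'\}$. If there were a point $w\in V_t\setminus\{y,y'\}$, then \eqref{e:third} would give $w\circ y\in\{y,y',z\}$, which is impossible. We may therefore name the points of a typical block so that
\[
f(y)=t\quad\text{and}\quad f(y')=\psi(t),\qquad\text{where }\psi(a)=\kappa-2a.
\]

Different blocks through $z$ have different points $y'$, so $\psi$ takes at least $v^{1/10}/4$ values. Its nonempty fibres have equal size. Hence almost all $a\in G$ are \emph{regular}, meaning that none of $a$, $\psi(a)$, $C+a$ lies in $T$.

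Let $a$ be regular, and suppose that $q=2$ or $\psi(a)\ne a$. Then there are distinct $y\in V_a$ and $y'\in V_{\psi(a)}$ with $y\circ y'\notin V_a$. This is clear if $q=1$ or $\psi(a)=a$. Otherwise, take $y'$ outside the block that contains $V_a$. By \eqref{e:third}, $\{z,y,y'\}$ is a typical block of type $a$.

We next show that $q|G|=2\cdot3^k$ for some $k$. If $q=2$, then the two labels on a typical block are equal. So $3a=\kappa$ for every regular $a$, and $3G=0$, as required.

Suppose that $q=1$, and let $R=\{a:\psi(a)\ne a\}$. This set is nonempty, since typical blocks exist. Its complement is either empty or a coset of $G[3]=\{g:3g=0\}$, so $|R|\ge|G|/2$. For each regular $a\in R$, the involution $\pi_z$ sends the point labelled $a$ to the point labelled $\psi(a)$. If $|G|$ were odd, then $\psi$ would permute $R$, so some $a\in R$ would have both $a$ and $\psi(a)$ regular. Then $\psi(\psi(a))=a$, which gives $3a=\kappa$, a contradiction. So $|G|$ is even and $\psi$ takes at most $|G|/2$ values. Since $\psi$ is injective on the regular elements of $R$, we get $|R|\le(1/2+o(1))|G|$. Hence $G[3]$ has index $2$, and $|G|=2\cdot3^k$.

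Finally, we count the points. We have found at least $v/3$ typical blocks $\{z,y,y'\}$. Choose one so that the blocks joining $y$ to $Z\setminus\{z\}$ are clean, and so that $b^*=\kappa-f(y)-b$ lies outside $T$ for every $b\in T$. Label each point of $Z\setminus\{z\}$ by the type of its block through $y$. These labels lie in $T$, so each label outside $T$ occurs $q$ times on $V\setminus\{z\}$. On $V\setminus\{z,y,y'\}$, the involution $\pi_y$ exchanges the labels $b$ and $b^*$. The labels $f(y)$ and $f(y')=f(y)^*$ both lie outside $T$. Hence each $b\in T$ occurs as often as $b^*$, namely $q$ times. Therefore $v-1=q|G|=2\cdot3^k$.
\end{proof}

\section{Concluding remarks}

We have not computed how large the orders in our theorems must be. We know of no order $v\equiv1\bmod6$ with $v>1$ for which the conclusion of Theorem~\ref{t:orders} fails, and it would be interesting to decide whether there is one.

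Rosa and Colbourn \cite{RC} also conjectured that systems with no parallel class exist for every order $v\equiv3\bmod6$ greater than $9$. Bryant and Horsley \cite{BH2} constructed a sparse infinite family. Our argument does not settle this half of the conjecture, because the proof of Lemma~\ref{l:nofan} needs the freedom to leave one point uncovered. For the same reason it does not prove Ryser's conjecture that every latin square of odd order has a transversal.

Finally, the squares in Theorem~\ref{t:meet} differ from the addition table of $\Z_n$ in at most $23$ rows. Their construction depends on $n$ being even. It leaves open the question from \cite{GW} of whether a latin square of odd order greater than $9$ can have a pinned entry.

\end{document}
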